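\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Edge reconstruction of zeta functions\\ and of graphs with linearly many edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
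\subjclass[2020]{05C60, 05C50, 05C25, 11M36}
\keywords{Edge reconstruction conjecture, Ihara zeta function, average degree}

\begin{abstract}
Cornelissen and Kool reconstructed the Ihara zeta function of a graph from its edge deck when the average degree is at least $4$. We remove the degree hypothesis, and for simple graphs we reconstruct the zeta function from the vertex deck as well. We then prove that a simple graph of average degree at least $256$ is itself edge-reconstructible. This replaces the $n\log_2 n$ edges in M\"uller's theorem of 1977 by $128n$, and reduces the edge reconstruction conjecture to graphs of bounded average degree.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G=(V,E)$ be a finite graph with $n$ vertices, $m$ edges and average degree $\bar d=2m/n$. Graphs are simple unless they are called multigraphs, which may have loops and parallel edges. The isomorphism classes of the graphs $G-e$ are the \emph{cards} of $G$, and they form a multiset, the \emph{edge deck}. An invariant of $G$ is \emph{edge-reconstructible} if it is shared by every graph with the same edge deck. Deleting vertices instead of edges gives the notion of a \emph{vertex-reconstructible} invariant.

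Harary's conjecture \cite{Harary} says that the isomorphism class of $G$ is edge-reconstructible whenever $m\geq4$. Lov\'asz \cite{Lovasz} proved it for $m>\frac12\binom n2$, and M\"uller \cite{Muller} for $2^{m-1}>n!$, hence for $\bar d\geq 2\log_2 n$. To our knowledge, this has remained the best condition in terms of $m$ and $n$. A lemma of Nash-Williams \cite{NW} gives more under structural hypotheses, such as a bound on the maximum degree (Caunter and Nash-Williams, see \cite{Bondy}), an excluded induced star \cite{EPY,Krasikov}, or a Hamiltonian path \cite{Pyber90}. However, Pyber \cite{Pyber96} constructed graphs with average degree of order $\sqrt{\log n}$ that satisfy the conclusion of that lemma, so the lemma alone cannot give a constant bound on $\bar d$.

One can also try to reconstruct particular invariants, as Tutte \cite{Tutte} did for the characteristic polynomial. The \emph{edge adjacency matrix} $T=T_G$ is indexed by the $2m$ oriented edges. Its entry is $1$ if the second edge starts where the first one ends and is not its reverse, and $0$ otherwise. The \emph{Ihara zeta function} is
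\[ \zeta_G(u)=\det(1-uT)^{-1}, \]
and $N_r=\tr T^r$ counts closed non-backtracking walks of length $r$. Cornelissen and Kool (\cite{CK}, Theorem 1(i),(ii)) proved that $\zeta_G$ and $N_r$ are edge-reconstructible for connected multigraphs without end-vertices (vertices of degree one), provided that $\bar d\geq4$. Our first result needs no hypothesis on $\bar d$.

\begin{introtheorem}\label{A}
The zeta function $\zeta_G$, the spectrum of $T$ and the numbers $N_r$ are
\begin{enumerate}
\item[\textup{(i)}] edge-reconstructible, if $G$ is a connected multigraph without end-vertices, or any simple graph with at least four edges;
\item[\textup{(ii)}] vertex-reconstructible, if $G$ is any simple graph with at least three vertices.
\end{enumerate}
\end{introtheorem}

Our main result is that a constant bound on the average degree is enough to reconstruct not just these invariants, but the whole graph.

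\begin{introtheorem}\label{B}
Every simple graph of average degree $\bar d\geq256$ is edge-reconstructible.
\end{introtheorem}

Parts (iii)--(v) of the theorem in \cite{CK} concern quantities attached to an edge $e$, and state that for $\bar d>4$ these are reconstructible functions of the card $G-e$. This formulation needs a correction: we show in Section \ref{local} that two of the quantities can differ on edges with isomorphic cards. One can still ask for the multiset of pairs (card, value), and Theorem \ref{B} provides it for simple graphs with $\bar d\geq256$. Our proofs do not use the results of \cite{CK}.

Here is an outline of the proofs. Theorem \ref{A} comes from the observation that the determinant in Bass's formula has degree at most $n$ as a polynomial in the edges (Section \ref{zeta}). For Theorem \ref{B}, the lemma of Nash-Williams applies as soon as $G$ has a spanning tree with not too many more automorphisms than $G$ itself. We construct a spanning tree from the order of the degrees (Section \ref{tree}). It can only have too many automorphisms if vertices of large degree carry many different small pieces of the graph. To exclude this, we prove a second inequality, by a rank argument, which bounds the number of different pieces in terms of the number of ways to place the vertices of large degree (Section \ref{ineq}). That number is estimated in Section \ref{count}, and the two estimates are combined by descending induction on the degree in Section \ref{main}.

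We do not prove the full conjecture, which remains \emph{open} for $\bar d<256$. The constant has not been optimized, and M\"uller's condition is numerically better for $n\leq2^{128}$. We also leave open whether Theorem \ref{B} extends to multigraphs.

\section{Inclusion--exclusion and reconstruction of $\zeta_G$}\label{zeta}

\begin{notation}
For a multigraph $G$ with adjacency matrix $A$ and diagonal degree matrix $D_G$, where a loop contributes $2$ to both, put $B_G=\det(1-uA+u^2(D_G-1))$. The formula of Bass \cite{Bass}, valid for every finite multigraph, is
\begin{equation}\label{bass}
\zeta_G^{-1}=(1-u^2)^{m-n}B_G.
\end{equation}
An \emph{embedding} is an injective homomorphism, not necessarily onto an induced subgraph, and $\emb(Z,G)$ is the number of embeddings of $Z$ in $G$.
\end{notation}

We use three standard facts about simple graphs $G,H$ with the same edge deck and $m\geq4$ edges. They have the same degree sequence. They are isomorphic if one of them has two components that contain edges (for both facts, see \cite{Bondy}, Corollary 6.14). Finally, Kelly's lemma says that
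\begin{equation}\label{kelly}
\emb(Z,G)=\emb(Z,H)\quad\text{if $Z$ has fewer than $m$ edges},
\end{equation}
as follows from $(m-|E(Z)|)\emb(Z,G)=\sum_e\emb(Z,G-e)$. By the first two facts, if $G\not\cong H$, then deleting the isolated vertices leaves two \emph{connected} non-isomorphic graphs with the same edge deck.

\begin{lemma}\label{alt}
If $G$ is a multigraph with $m>n$, then $\sum_{S\subseteq E}(-1)^{|S|}B_{G-S}=0$. Equivalently,
\begin{equation}\label{formula}
\zeta_G^{-1}=\sum_{\emptyset\neq S\subseteq E}(-1)^{|S|+1}(1-u^2)^{|S|}\,\zeta_{G-S}^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Encode $G-S$ by the indicator vector $x\in\{0,1\}^E$ of its edge set. The entries of the $n\times n$ matrix defining $B_{G-S}$ are affine functions of $x$, so its determinant is a polynomial of degree at most $n<m$ in $x$. Every monomial therefore omits a variable, and its alternating sum over $\{0,1\}^E$ vanishes. Now apply \eqref{bass}.
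\end{proof}

Since $m$ and $\zeta_G$ determine the spectrum of $T$, and hence $N_r$, it suffices to prove Theorem \ref{A} for $\zeta_G$. Recall that $\zeta_G^{-1}=1$ for a forest, and that $\zeta_G^{-1}=(1-u^k)^2$ if $G$ has exactly one cycle, of length $k$.

\begin{proof}[Proof of Theorem \ref{A}\textup{(i)}]
Deleting $k-1$ further edges from the cards in all possible ways produces each $G-S$ with $|S|=k$ exactly $k$ times. So the deck determines the right hand side of \eqref{formula}, which settles the case $m>n$.

Suppose that $m\leq n$. A connected multigraph without end-vertices is then a cycle, and its cards are paths. Any multigraph with this deck is a path with one added edge and has no bridge, so it is the same cycle.

For simple graphs we may assume that $G$ and $H$ are connected, since isolated vertices do not affect $\zeta_G$. If $m<n$, both are trees. If $m=n$, both have exactly one cycle. By \eqref{kelly}, if one of these cycles has length $k<m$, then so does the other. Thus the two lengths agree.
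\end{proof}

\begin{proof}[Proof of Theorem \ref{A}\textup{(ii)}]
For $Z\subseteq E$, put $\beta(Z)=\sum_{S\subseteq Z}(-1)^{|Z\setminus S|}B_{(V,S)}$. Then $B_G=\sum_{Z\subseteq E}\beta(Z)$, and $\beta(Z)$ depends only on the isomorphism class of $(V,Z)$. By Lemma \ref{alt}, it vanishes if $|Z|>n$. If $(V,Z)$ is connected and $|Z|\leq n$, then $(V,Z)$ has at most one cycle. In that case \eqref{bass} shows that $\beta(Z)$ depends only on $n$ and the length of the cycle, if there is one. As $m$ is vertex-reconstructible, it remains to count
\begin{enumerate}
\item[(a)] the disconnected spanning subgraphs of each isomorphism type,
\item[(b)] the spanning trees,
\item[(c)] the connected spanning subgraphs with exactly one cycle, of a given length $k$.
\end{enumerate}

We recall how this is done by the method of Tutte \cite{Tutte} and Kocay \cite{Kocay} (see also \cite{Thatte}). Let $F_1,\dots,F_r$ be graphs with fewer than $n$ vertices. Kocay's lemma states that the number of tuples of subgraphs $F_i'\cong F_i$ of $G$ that together cover $V$ is vertex-reconstructible. Taking the components of a disconnected graph on $n$ vertices gives (a). Consequently, for any list $F_1,\dots,F_r$, we also know the number of covering tuples with connected union. Taking $n-1$ single edges gives (b). Taking a $k$-cycle and $n-k$ single edges gives (c) for $k<n$. The case $k=n$ follows by subtraction, since there are $\binom mn$ spanning subgraphs with $n$ edges.
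\end{proof}

\begin{remark}
Four edges are needed in (i): the star $K_{1,3}$ and a triangle with an isolated vertex have the same edge deck and different zeta functions. Under the hypotheses of (i), the deck and the card $G-e$ also determine $\tr T_G^r-\tr T_{G-e}^r$, the number of closed non-backtracking walks of length $r$ that use $e$ at least once.
\end{remark}

\section{Two inequalities for a non-reconstructible graph}\label{ineq}

Suppose that Theorem \ref{B} is false. Deleting isolated vertices does not lower the average degree, so we may make the following assumption until the end of Section \ref{main}:
\begin{center}
\emph{$G$ and $H$ are non-isomorphic connected graphs with the same edge deck, and $\bar d\geq256$.}
\end{center}
Logarithms are to base $2$. The first inequality is a consequence of the lemma of Nash-Williams \cite{NW}; we include the short argument.

\begin{lemma}\label{nw}
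Every spanning tree $\Theta$ of $G$ satisfies $\emb(\Theta,G)\geq2^{m-n}|\Aut G|$.
\end{lemma}

\begin{proof}
For $X\in\{G,H\}$ and $S\subseteq E$, let $b_X(S)$ count the bijections $V\to V(X)$ under which the edges sent to non-edges are exactly those in $S$. By inclusion--exclusion,
\[ b_X(S)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\emb(G-S',X). \]
So \eqref{kelly} gives $b_G(S)-b_H(S)=(-1)^{|S|}|\Aut G|$, and $b_G(S)\geq|\Aut G|$ if $|S|$ is even. Now sum over the $2^{m-n}$ even subsets of $E\setminus E(\Theta)$.
\end{proof}

\begin{notation}
Let $W\subseteq V$. Two components of $G-W$ are \emph{twins} if they are equal, or if some automorphism of $G$ interchanges them and fixes every other vertex. This is an equivalence relation. For a set $\cC$ of components of $G-W$, let $G-\cC$ be the graph obtained by deleting their vertices. Let $\cA(W,\cC)$ be the set of maps $W\to V$ that extend to an embedding of $G-\cC$ in $G$. The group $\Aut G$ acts on this set by composition, and we write $\nu(W,\cC)$ for the number of orbits.
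\end{notation}

\begin{proposition}\label{rank}
If the twin relation divides $\cC$ into classes of sizes $p_1,\dots,p_k$, then
\[ \prod_{i=1}^k(p_i+1)\leq\bigl(m^3\,\nu(W,\cC)\bigr)^2. \]
\end{proposition}

The proof glues labelled graphs, as in the theory of connection matrices \cite{FLS}. Its last step adapts the method of partial derivatives \cite{NiW,GKPT}, in a form close to an argument of Rolnick and Tegmark \cite{RT}.

\begin{proof}
We may assume that $\cC\neq\emptyset$. Put $F=G-\cC$ and $\nu=\nu(W,\cC)$. A \emph{$W$-graph} is a graph $X$ with an injection $\omega\colon W\to V(X)$, and maps between $W$-graphs are required to respect these injections. Let $\Omega$ be the set of isomorphism classes of $W$-graphs $(X,\omega)$, with $X\in\{G,H\}$, in which the $W$-graph $F$ embeds.

\emph{Step 1: the size of $\Omega$.} Exactly $\nu$ classes have $X=G$; choose a representative $(G,\omega')$ for each. Now let $\tau$ embed $F$ in $(H,\omega)$. As $F$ has fewer than $m$ edges, its image avoids some edge $f$ of $H$. There is an isomorphism $\phi\colon H-f\to G-e$ for some $e\in E$, and $\phi\tau$ embeds $F$ in $G$. After composing $\phi$ with an automorphism of $G$, we may assume that $\phi\omega$ is one of the chosen maps $\omega'$. Then $(H,\omega)\cong(G-e+\phi(f),\omega')$. Since $n\leq m$, it follows that
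\begin{equation}\label{omega}
|\Omega|\leq\nu\Bigl(1+m\binom n2\Bigr)\leq\tfrac12m^3\nu.
\end{equation}

\emph{Step 2: a linear functional.} Choose a component $K$ in the $i$-th class, and let $\gamma_i$ be the $W$-graph on $W\cup K$ formed by the edges of $G$ that meet $K$. The $W$-graphs $\gamma_i$ are pairwise non-isomorphic, because an isomorphism would yield an automorphism interchanging the two components. For $q\in\mathbf Z_{\geq0}^k$, let $F_q$ be obtained from $F$ by gluing on $q_i$ copies of each $\gamma_i$ along $W$. These $W$-graphs are also pairwise non-isomorphic, as one sees by counting the components of $F_q-W$ of each type. For $p=(p_1,\dots,p_k)$ we have $F_p\cong G$. Let $\cP$ be the set of all $q$ such that $F_q$ is isomorphic, as a graph, to $G$ or $H$. Each such $F_q$ represents an element of $\Omega$, so
\[ p\in\cP\quad\text{and}\quad|\cP|\leq|\Omega|. \]

Let $y_0(X,\omega)$ and $y_i(X,\omega)$ count the embeddings of the $W$-graphs $F$ and $\gamma_i$ in $(X,\omega)$. Put $y^q=y_1^{q_1}\cdots y_k^{q_k}$ and
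\[ \Lambda(q)=\sum_\omega(y_0y^q)(G,\omega)-\sum_\omega(y_0y^q)(H,\omega), \]
where $\omega$ runs over all injections. The two sums count the homomorphisms from $F_q$ to $G$, respectively $H$, that are injective on $F$ and on each glued copy of each $\gamma_i$. Sorting these homomorphisms by their fibres gives
\[ \Lambda(q)=\sum_Z\bigl(\emb(Z,G)-\emb(Z,H)\bigr). \]
Here $Z$ runs over the quotients of $F_q$ by the vertex partitions that arise from such injectivity conditions, with parallel edges merged. One term is $Z=F_q$, and all other $Z$ have fewer vertices. A term where $Z$ has fewer than $m$ edges vanishes by \eqref{kelly}. If $Z$ has $m$ edges, an embedding of $Z$ in $G$ or $H$ is an isomorphism, since these graphs have no isolated vertices.

Write $\|q\|=(|E(F_q)|,|V(F_q)|)$, an affine function of $q$, and order such pairs lexicographically. We have shown that
\begin{equation}\label{vanish}
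\text{for }\|q\|\leq(m,n),\qquad \Lambda(q)\neq0\iff q\in\cP.
\end{equation}

\emph{Step 3: the rank.} Let $I=\{q:0\leq q_i\leq p_i\text{ for all }i\}$, and consider the matrix
\[ M=\bigl(\Lambda(p+q-q')\bigr)_{q,q'\in I}. \]
The pair $(X,\omega)$ contributes to $M$ the matrix with entries $\pm y_0\,y^q\,y^{p-q'}$. This matrix has rank at most one, depends only on the isomorphism class of $(X,\omega)$, and is zero unless that class lies in $\Omega$. Hence $\operatorname{rank}M\leq|\Omega|$.

Say that distinct $q,q'\in I$ \emph{conflict} if $p+q-q'$ or $p+q'-q$ lies in $\cP$. Each $q$ conflicts with at most $2(|\cP|-1)$ others, so a greedy choice gives a conflict-free set $Q\subseteq I$ with $|Q|\geq|I|/(2|\cP|)$. If $q,q'\in Q$ are distinct and $\|q\|\leq\|q'\|$, then $\|p+q-q'\|\leq(m,n)$, and $M_{q,q'}=0$ by \eqref{vanish}. The diagonal entries equal $\Lambda(p)\neq0$. So the submatrix on $Q$, ordered by $\|\cdot\|$, is triangular and invertible. Therefore $|Q|\leq|\Omega|$, and $|I|\leq2|\Omega|^2$. Now apply \eqref{omega}.
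\end{proof}

\section{A tree adapted to the degrees}\label{tree}

We use the elimination tree associated with the order of the degrees.

\begin{notation}
Write $d(v)$ for the degree of $v$ in $G$, and $\vol(C)=\sum_{v\in C}d(v)$. Fix a linear order on $V$ in which the degrees are non-decreasing, and let $\rho$ be the last vertex. Let $C_v$ be the vertex set of the component containing $v$ in the subgraph induced on $\{u:u\leq v\}$; thus $v=\max C_v$. For $v\neq\rho$, the set $C_v$ has neighbours outside itself, and all of them are larger than $v$. The least one is the \emph{parent} $a(v)$ of $v$, and $v$ is a \emph{child} of $a(v)$.

The sets $C_v$, for $v$ a child of $a$, are exactly the components adjacent to $a$ in the subgraph induced on $\{u:u<a\}$. They partition $C_a\setminus\{a\}$, and there are at most $d(a)$ of them.

Two children $v,v'$ of the same vertex are \emph{twins} if $v=v'$, or if some automorphism of $G$ interchanges $C_v$ and $C_{v'}$ and fixes every other vertex. Let $t(v)$ be the size of the twin class of $v$. Twins have the same degree, since $d(v)$ is the largest degree in $C_v$.
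\end{notation}

\begin{notation}\label{W}
Let $D$ be a positive integer and $W=\{v:d(v)\geq D\}$. Put $w=|W|$ and
\[ \Phi(W)=\sum_{v\in W\setminus\{\rho\}}\log\frac{d(a(v))}{t(v)},\qquad h(w)=w\log\frac{2m}{w},\qquad h(0)=0. \]
If $W\neq\emptyset$, put $x=2m/w$, so that $x\geq\max(D,256)$ and $2^{h(w)}=x^w$. Let $\Aut(G)^W$ be the group of permutations of $W$ induced by $\Aut G$.

For $v\in W\setminus\{\rho\}$, choose a path from $a(v)$ to $v$ whose other vertices lie in $C_v$. Let $P_v$ be its initial segment up to the first vertex of $W$ after $a(v)$, and call that vertex $u(v)$. Thus $u(v)\in W\cap C_v$, and the interior of $P_v$ is empty or lies in one component of $G-W$.
\end{notation}

\begin{lemma}\label{twins}
If $W\neq\emptyset$, the pairs $\{a(v),u(v)\}$ for $v\in W\setminus\{\rho\}$ form a spanning tree on $W$, and
\[ \prod_{v\in W\setminus\{\rho\}}d(a(v))\,d(u(v))\leq(3x)^w\,2^{\Phi(W)}\,|\Aut(G)^W|. \]
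\end{lemma}

\begin{proof}
For $a\in W$, the set $W\cap C_a$ consists of $a$ and the sets $W\cap C_v$ for the children $v\in W$ of $a$. By induction on $a$, the given pairs connect $W\cap C_a$. Taking $a=\rho$ proves the first claim.

The order of $\Aut(G)^W$ is the product, over $v\in W$, of the length of the orbit of $v$ under the pointwise stabilizer of $\{u:u>v\}$. If $v'<v$ is a twin of $v$, the automorphism interchanging $C_v$ and $C_{v'}$ lies in this stabilizer and sends $v$ into $C_{v'}$. So the $r$-th vertex of a twin class has an orbit of length at least $r$, and a class of size $t$ contributes at least $t!\geq(t/3)^t$. It follows that
\[ \prod_v d(a(v))=2^{\Phi(W)}\prod_v t(v)\leq2^{\Phi(W)}\,3^w\,|\Aut(G)^W|. \]
Finally, $d(u(v))\leq d(v)$, and $\prod_{v\in W}d(v)\leq x^w$ by the inequality of arithmetic and geometric means.
\end{proof}

\section{Placing the vertices of large degree}\label{count}

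We first bound the action of an automorphism group on a subset of the vertices. The stabilizer chain in the proof is a standard one (compare \cite{Luks}). The point is that the second bound does not depend on the number of vertices outside the subset.

\begin{lemma}\label{group}
Let $Y$ be a connected graph, with degrees denoted by $d_Y$.
\begin{enumerate}
\item[\textup{(a)}] The order of a vertex stabilizer in $\Aut Y$ divides $\prod_y d_Y(y)!$.
\item[\textup{(b)}] Let $W$ be a set of $w\geq1$ vertices, outside which all degrees are at most $D$. The group $\Gamma$ of permutations of $W$ induced by automorphisms of $Y$ that preserve $W$ satisfies
\[ |\Gamma|\leq w\,D^{3w}\prod_{b\in W}d_Y(b)!. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) List the vertices as $y_1,y_2,\dots$, starting at the given vertex, so that each later one is adjacent to an earlier one. Let $A_r$ be the pointwise stabilizer of $y_1$ and of all neighbours of $y_1,\dots,y_r$. Then $A_{r-1}$ fixes $y_r$ and acts on its neighbours with kernel $A_r$. So $|A_{r-1}:A_r|$ divides $d_Y(y_r)!$, and the last group is trivial.

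(b) A point stabilizer $\Gamma_0$ in $\Gamma$ has index at most $w$. Its order divides $w!$, and by (a) it divides $\prod_y d_Y(y)!$. Hence the part of $|\Gamma_0|$ composed of primes larger than $D$ divides $\prod_{b\in W}d_Y(b)!$. For a prime $\pi\leq D$ we have $D\leq(2\pi-1)\lfloor D/\pi\rfloor\leq3(\pi-1)\lfloor D/\pi\rfloor$. The exponent of $\pi$ in $w!$ is therefore at most
\[ \frac{w}{\pi-1}\leq\frac{3w}{D}\Bigl\lfloor\frac D\pi\Bigr\rfloor. \]
So the remaining part of $|\Gamma_0|$ is at most $(D!)^{3w/D}\leq D^{3w}$.
\end{proof}

Return to Notation \ref{W}, with $D\geq4$ and $W\neq\emptyset$. Call a component of $G-W$ \emph{small} if its volume is at most $D$, and \emph{large} otherwise. A \emph{connector} is a small component that meets one of the paths $P_v$. There are at most $w$ connectors.

\begin{proposition}\label{types}
Let $\cC$ be a set of small components, none of them a connector, such that every vertex of $W$ has degree at least $D$ in $G-\cC$. If the twin relation divides $\cC$ into classes of sizes $p_1,\dots,p_k$, then
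\[ \sum_{i=1}^k\log(p_i+1)\leq2\Phi(W)+28h(w). \]
\end{proposition}

\begin{proof}
We will show that
\begin{equation}\label{nu}
\nu(W,\cC)\leq x^{11w}\,2^{\Phi(W)}.
\end{equation}
Since $m\leq xw\leq x^w$, the result then follows from Proposition \ref{rank}.

Let $\tau$ be an embedding of $F=G-\cC$ in $G$. The degree hypothesis forces $\tau(W)=W$. Let $L$ be the union of the large components. Every edge meeting $L$ belongs to $F$, so $\tau$ maps a large component into a component of at least the same volume. Thus $\tau(L)=L$. Being an injective homomorphism from the finite graph $G[L]$ to itself, $\tau|_L$ is an automorphism of $G[L]$. It also follows that $\tau$ maps each small component in $F$ into a small component.

Let $\cU$ consist of the edges of $G$, together with the pairs of vertices of $W$ adjacent to a common small component. A small component $K$ has at most $\vol(K)\leq D$ neighbours, so
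\[ |\cU|\leq m+\sum_{K\text{ small}}\binom{\vol(K)}2\leq m+\frac{D-1}2\cdot2m=Dm. \]

We define a set $\cM\subseteq\cU$ of \emph{marks}. For each $v\in W\setminus\{\rho\}$, if $P_v$ passes through a large component, we mark its first and last edge. Otherwise we mark the pair $\{a(v),u(v)\}$. All the paths $P_v$ lie in $F$, so $\tau(\cM)\subseteq\cU$ by the previous paragraph on $\tau$. As $|\cM|\leq2w\leq Dm/2$, the number of possibilities for the set $\tau(\cM)$ is at most
\[ \binom{Dm}{2w}\leq\Bigl(\frac{3Dm}{2w}\Bigr)^{2w}\leq x^{4w}. \]

Let $Y$ be the graph whose vertices are those of $W$ and of the large components that meet a mark. Its edges are the marks and the edges inside those components. It is connected by Lemma \ref{twins}, and its degrees outside $W$ are less than $D$. The graph $\tau(Y)$ is determined by $\tau(\cM)$, because $\tau$ maps large components isomorphically onto large components. So two embeddings with the same image of $\cM$ differ on $W$ by an element of the group $\Gamma$ of Lemma \ref{group}(b). Therefore
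\[ |\cA(W,\cC)|\leq x^{4w}\cdot w\,D^{3w}\prod_{b\in W}d_Y(b)!. \]

For $b\in W$, each edge of $G$ at $b$ accounts for at most $D$ marks at $b$, so $d_Y(b)\leq D\,d(b)$. Each $v$ contributes at most one mark at $a(v)$, at most one at $u(v)$, and none at other vertices of $W$. Lemma \ref{twins} now gives
\[ \prod_{b\in W}d_Y(b)!\leq\prod_{v\in W\setminus\{\rho\}}D^2\,d(a(v))\,d(u(v))\leq D^{2w}(3x)^w\,2^{\Phi(W)}\,|\Aut(G)^W|. \]
The elements of $\cA(W,\cC)$ are permutations of $W$, so every orbit of $\Aut G$ on this set has length $|\Aut(G)^W|$. Using $D\leq x$, we obtain $\nu(W,\cC)\leq w\,3^wx^{10w}2^{\Phi(W)}$. This implies \eqref{nu}, because $w\,3^w\leq6^w\leq x^w$.
\end{proof}

\section{Reconstruction of graphs of large average degree}\label{main}

\begin{notation}
For $i\geq0$, put $W_i=\{v:d(v)\geq2^i\}$ and $w_i=|W_i|$. Then $W_0=V$, and
\begin{equation}\label{dyadic}
2^iw_i\leq2m,\qquad\sum_{i\geq0}2^iw_i\leq\sum_v2d(v)=4m.
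\end{equation}
Let $V_j$ be the set of vertices $v\neq\rho$ with $2^j\leq d(a(v))<2^{j+1}$. Call $v\in V_j$ \emph{common} if $\vol(C_v)\leq2^{j/3}$ and $t(v)\geq2^{j/3}$. This property depends only on the twin class of $v$.
\end{notation}

Our aim is the bound $\Phi(W_i)\leq13h(w_i)$. The next lemma extracts structure from this bound at one scale, and the structure will give the bound at lower scales.

\begin{lemma}\label{scale}
Let $j\geq96$, and suppose that $\Phi(W_{j-1})\leq13h(w_{j-1})$. Then
\begin{enumerate}
\item[\textup{(a)}] at most $1080\,j\,m\,2^{-j/3}$ vertices of $V_j$ are not common;
\item[\textup{(b)}] the common vertices of $V_j$ form at most $433(w_{j-1}+4^{-j}m)$ twin classes.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V_j\neq\emptyset$. Put $s=2^{j/3}$, $D=2^{j-1}$, $W=W_{j-1}$, $w=w_{j-1}$ and $B=54h(w)$; note that $w\leq B$. For $v\in V_j$, all neighbours of $C_v$ outside $C_v$ have degree at least $2^j$.

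If $v\in V_j\setminus W_j$, then $C_v$ is a component of $G-W_j$, and distinct $v$ give distinct components. So at most $w_j+2m/s\leq4m/s$ vertices $v\in V_j$ have $\vol(C_v)>s$.

Call the remaining sets $C_v$, for $v\in V_j$, \emph{pieces}. Every piece is a small component of $G-W$. Two pieces $C_v,C_{v'}$ are twin components exactly when $v,v'$ are twins, because twin components have the same neighbours in $W$ and hence give the same parent. At most $w$ twin classes of pieces contain a connector; call the other classes \emph{free}.

Call a set $\cC$ of pieces from free classes \emph{admissible} if each $b\in W$ sends at most $d(b)/2$ edges to its members. A vertex of $W$ adjacent to a piece has degree at least $2D$. So Proposition \ref{types} applies to every admissible set, and gives
\begin{equation}\label{adm}
\sum_i\log(p_i+1)\leq B.
\end{equation}

(a) Choose one piece from each free class, and let $\cC$ be a maximal admissible subset of the chosen pieces. By \eqref{adm}, $|\cC|\leq B$. Each chosen piece outside $\cC$ has a neighbour $b\in W$ that sends more than $d(b)/2-s\geq d(b)/4$ edges to the members of $\cC$. These members receive at most $sB$ edges in total, so the degrees of all such vertices $b$ add up to at most $4sB$. Hence at most $4sB$ chosen pieces lie outside $\cC$, and the number of twin classes of pieces is at most
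\[ w+B+4sB\leq5sB. \]
The classes with fewer than $s$ members thus contain at most $5s^2B$ pieces. The function $h$ is increasing on $[0,m/2]$, and $w\leq4m2^{-j}$, so $B\leq216(j-1)m/s^3$. The number of vertices of $V_j$ that are not common is therefore at most
\[ \frac{4m}s+\frac{1080(j-1)m}s\leq\frac{1080\,jm}s. \]

(b) From each free class of size $t\geq s$, take $\lfloor t/2\rfloor$ pieces. A vertex of $W$ sends equally many edges to twin pieces, so the resulting set is admissible. Each of these classes contributes at least $\log(s/2)\geq j/4$ to the left hand side of \eqref{adm}. The number of common classes is therefore at most
\[ w+4B/j=w+216h(w)/j. \]
Since $\log z\leq z$ for all $z>0$, we have
\begin{equation}\label{logz}
\log z\leq c+2^{-c}z\quad\text{for all real $c$ and all $z>0$}.
\end{equation}
Taking $z=2m/w$ and $c=2j$ gives $h(w)\leq2jw+2\cdot4^{-j}m$, and (b) follows.
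\end{proof}

\begin{proposition}\label{phi}
For all $i\geq0$ we have $\Phi(W_i)\leq13h(w_i)$.
\end{proposition}

\begin{proof}
We use descending induction on $i$. The statement is trivial when $W_i$ is empty. Otherwise put $\ell=\log(2m/w_i)$ and $J=\lceil12\ell\rceil$. Then $\ell\geq\max(8,i)$, so every $j\geq J$ satisfies $j\geq96$ and $j-1>i$. By the induction hypothesis, Lemma \ref{scale} applies to all these $j$.

Consider the term $\log\bigl(d(a(v))/t(v)\bigr)$ of $\Phi(W_i)$. If $d(a(v))<2^J$, it is at most $J$. If $v\in V_j$ with $j\geq J$ and $v$ is not common, it is at most $j+1$. If $v\in V_j$ with $j\geq J$ and $v$ is common, we bound it by $J+2^{-J}d(a(v))/t(v)$, using \eqref{logz}. The sum of $d(a(v))/t(v)$ over a twin class in $V_j$ is less than $2^{j+1}$. Hence
\[ \Phi(W_i)\leq Jw_i+433\cdot2^{-J}\sum_{j\geq J}2^{j+1}(w_{j-1}+4^{-j}m)+1080\,m\sum_{j\geq J}j(j+1)2^{-j/3}. \]
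By \eqref{dyadic}, the first sum is at most $17m$. In the second sum, the ratio of consecutive terms is at most $\frac{98}{96}2^{-1/3}<\frac56$, so that sum is at most $6J(J+1)2^{-J/3}$. Thus
\[ \Phi(W_i)\leq Jw_i+7361\,m\,2^{-J}+6480\,J(J+1)\,m\,2^{-J/3}\leq Jw_i+2^{13}J^2m\,2^{-J/3}. \]
Substituting $m=2^{\ell-1}w_i$ and $12\ell\leq J\leq12\ell+1$, we find
\[ \Phi(W_i)/w_i\leq12\ell+1+2^{12-3\ell}(12\ell+1)^2. \]
The last term is decreasing for $\ell\geq8$, and at $\ell=8$ it equals $97^2/2^{12}<3$. So $\Phi(W_i)\leq(12\ell+4)w_i\leq13h(w_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $D=1$ in Notation \ref{W}, so that $W=V$ and $x=\bar d$. The paths $P_v$ are single edges, and they form a spanning tree $\Theta$ of $G$. By Lemma \ref{group}(a), Lemma \ref{twins} and Proposition \ref{phi},
\[ |\Aut\Theta|\leq n\prod_{y\in V}d_\Theta(y)!\leq n\prod_{v\neq\rho}d(a(v))\,d(u(v))\leq n\,(3\bar d)^n\,\bar d^{\,13n}\,|\Aut G|. \]
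A spanning tree of $G$ is determined by the first edge on the path from each vertex to $\rho$. So $G$ has at most $\prod_vd(v)\leq\bar d^{\,n}$ spanning trees, and $\emb(\Theta,G)\leq\bar d^{\,n}|\Aut\Theta|$. Lemma \ref{nw} now gives
\[ 2^{m-n}\leq n\,3^n\,\bar d^{\,15n}\leq\bigl(6\,\bar d^{\,15}\bigr)^n, \]
that is, $2^{\bar d/2}\leq12\,\bar d^{\,15}$. At $\bar d=256$ this reads $2^{128}\leq12\cdot2^{120}$, which is false, and $2^{\bar d/2}/\bar d^{\,15}$ is increasing for $\bar d\geq256$. This contradiction proves the theorem.
\end{proof}

\section{Invariants attached to an edge}\label{local}

We now drop the assumption made in Section \ref{ineq}. Let $G$ be connected, without end-vertices, and not a cycle. Then $T$ is irreducible, and it has a positive Perron--Frobenius eigenvector $\mathbf p$, unique up to scaling. For an edge $e=ab$, parts (iii)(b) and (iv) of Theorem 1 in \cite{CK} concern the number of non-backtracking walks of a given length starting with $e$ in either direction, and the unordered pair $\{\mathbf p_{ab},\mathbf p_{ba}\}$. The following example uses the usual construction of pseudo-similar elements from a cyclic symmetry (compare \cite{GK}).

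\begin{proposition}\label{example}
There are simple graphs $G$, of arbitrarily large average degree, with edges $e_0,e_1$ such that $G-e_0\cong G-e_1$, but both of these quantities differ on $e_0$ and $e_1$.
\end{proposition}

\begin{proof}
Take vertices $a_i,b_i$ and edges $a_ia_{i+1}$, $b_ia_{i+1}$, for $i\in\mathbf Z/3\mathbf Z$. Join all six vertices to every vertex of a clique on $k\geq2$ further vertices, and call the result $K$. Put $e_i=a_ib_i$ and $G=K+e_0+e_1$. The average degree of $G$ exceeds $k+3$. The rotation $i\mapsto i+1$ maps $G-e_1=K+e_0$ onto $K+e_1=G-e_0$. In $G$ we have
\[ d(a_0)=d(a_1)=k+4,\qquad d(a_2)=k+3,\qquad d(b_0)=d(b_1)=k+2. \]

We compare the non-backtracking walks with four edges that start with $e_0$ to those that start with $e_1$. The walks that avoid the other edge correspond under the rotation. Those that end with the other edge correspond under reversal. In the remaining walks the other edge comes third, and the second edge is $a_0a_1$ or $b_0a_1$. Starting from $e_0$, there are $2(d(b_1)-1)=2k+2$ of these. Starting from $e_1$, there are $(d(b_0)-1)+(d(a_0)-1)=2k+4$. So the walk counts differ.

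Next let $T\mathbf p=\lambda\mathbf p$, where $\lambda>1$, and put $f(a)=\sum_{b\sim a}\mathbf p_{ab}$. For every edge $ab$ we have $f(b)=\lambda\mathbf p_{ab}+\mathbf p_{ba}$. Therefore $\lambda f(b)-f(a)=(\lambda^2-1)\mathbf p_{ab}$, which gives
\begin{equation}\label{pf}
\lambda f(b)>f(a)\ \text{ for }b\sim a,\qquad(\lambda^2-1+d(a))f(a)=\lambda\sum_{b\sim a}f(b).
\end{equation}
Suppose that $e_0$ and $e_1$ carry the same pair of entries of $\mathbf p$. Then $\{f(a_0),f(b_0)\}=\{f(a_1),f(b_1)\}$. If $f(b_0)=f(a_1)$, subtracting the equations at $a_1$ and $b_0$ gives $2f(a_1)=\lambda(f(a_2)+f(b_1))$, contrary to the inequality in \eqref{pf}. So $f(b_0)=f(b_1)$ and $f(a_0)=f(a_1)$. The equations at $b_0$ and $b_1$ then give $f(a_0)=f(a_2)$. Subtracting the equations at $a_1$ and $a_2$ yields $f(a_1)=\lambda f(b_0)$, which again contradicts \eqref{pf}.
\end{proof}

So no bound on the average degree makes these quantities functions of the card. What remains true for large $\bar d$ is the following immediate consequence of Theorem \ref{B}. It covers all the quantities in parts (iii)--(v) of Theorem 1 in \cite{CK}.

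\begin{corollary}\label{pairs}
Let $G$ be a simple graph with $\bar d\geq256$, and let $\iota(G,e)$ be any isomorphism invariant of a graph with a distinguished edge. Then the multiset of pairs $(G-e,\iota(G,e))$, for $e\in E$, is edge-reconstructible. \qed
\end{corollary}

\begin{question}
For the walk counts and the eigenvector entries considered above, does Corollary \ref{pairs} hold for all $\bar d>4$?
\end{question}

\end{document}
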